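\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}

\title{Self-organized criticality in the steady state of the\\ multiplicative coalescent with forest fires}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the mean-field forest fire model, the clusters of a graph on $n$ vertices merge according to the multiplicative coalescent, and lightning, which strikes each vertex at rate $\lambda$, breaks them into isolated vertices. R\'ath and T\'oth (2009) proved that for $1/n\ll\lambda\ll1$ the model becomes critical and stays critical on bounded time intervals. Its long-time behaviour, and in particular its stationary law, remained open.

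We prove that the stationary cluster size distribution converges to an explicit law with exponent $3/2$ if and only if $1/n\ll\lambda\ll1$. The convergence has a polynomial rate, and this law attracts every initial state exponentially fast. The same limit arises for any burning mechanism that produces few fires and few cycles. It follows that every solution of the R\'ath--T\'oth equations converges to equilibrium, and that the stationary graph converges locally to the steady state cluster, as conjectured by Crane (2018). The proof rests on a new dissipation inequality along the characteristics of a forced Burgers equation.
\end{abstract}

\section{Introduction}

Take $n$ vertices, and attach to each pair of them a Poisson clock of rate $1/n$. When a clock rings, the pair is joined by an edge, unless it is joined already. The connected components, or \emph{clusters}, of this random graph process follow the \emph{multiplicative coalescent} dynamics:
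\begin{equation}\label{merge}
\text{two clusters of sizes $i$ and $j$ merge at rate $ij/n$.}
\end{equation}
Started from the empty graph, the process is critical only around time $1$. Aldous \cite{A} found its scaling limit there, Aldous and Limic \cite{AL} classified the eternal versions of the coalescent, and Limic \cite{L} encoded each extreme version, at all times simultaneously, by a single L\'evy-type path.

If large clusters are occasionally destroyed, criticality need not be momentary. The forest fire model of Drossel and Schwabl \cite{DS} is a standard example of \emph{self-organized criticality}: its steady state is predicted to be critical although no parameter is tuned to a special value. This paper proves that prediction for the dynamics (\ref{merge}).

\subsection{The forest fire model in 2009}

To \emph{burn} a cluster is to delete all of its edges. In the model of R\'ath and T\'oth \cite{RT}, edges arrive as above, lightning strikes each vertex at rate $\lambda=\lambda(n)>0$, and the cluster of a struck vertex burns at once. Write $v^n_k(t)$ for the fraction of vertices in clusters of size $k$ at time $t$, and $v^n(t)=(v^n_k(t))_{k\ge1}$. The \emph{R\'ath--T\'oth equations} are
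\begin{equation}\label{RT}
\frac{dv_k}{dt}=\frac k2\sum_{i+j=k}v_iv_j-kv_k\quad(k\ge2),\qquad \sum_{k\ge1}v_k=1 .
\end{equation}
By a \emph{solution} we mean a family of continuous non-negative functions that satisfies (\ref{RT}). The mass burnt by time $t$ is then
\begin{equation}\label{defPhi}
\Phi(t)=v_1(t)-v_1(0)+\int_0^tv_1(s)\,ds .
\end{equation}
We recall the main result of \cite{RT} for the empty initial graph. It will not be used in the proofs.

\begin{thm}[\cite{RT}]\label{TRT}
The equations (\ref{RT}) have a unique solution with $v_1(0)=1$. For every $t\ge1$, its tail $\sum_{j\ge k}v_j(t)$ is of order $k^{-1/2}$. If $1/n\ll\lambda\ll1$ and the graph is initially empty, then $v^n_k(t)\to v_k(t)$ in probability for each fixed $k$ and $t$.
\end{thm}

\subsection{The steady state in 2018}

The only constant solution of (\ref{RT}) is
\begin{equation}\label{defw}
w_k=\frac{2}{k\,4^k}\binom{2k-2}{k-1}\sim\frac{k^{-3/2}}{2\sqrt\pi},\qquad \sum_{k\ge1}w_ke^{-kx}=1-\sqrt{1-e^{-x}} .
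\end{equation}
It burns mass at rate $1/2$. The finite model can reach the empty graph from every state, so it has a unique stationary law. Theorem \ref{TRT} gives no information on this law, since it takes $n\to\infty$ with $t$ fixed. The following questions have remained open (see \cite{RT,CFT,C,CRY}).
\begin{itemize}
\item[(Q1)] Does every solution of (\ref{RT}) converge to $w$ as $t\to\infty$?
\item[(Q2)] Does $v^n$ converge to $w$ under the stationary law?
\end{itemize}

Crane \cite{C} made a finer conjecture. His \emph{steady state cluster} is a random finite tree defined recursively. With probability $1/2$ it is a single vertex. Otherwise it consists of two independent copies of itself, joined by an edge between two uniformly chosen vertices. Write $w_\tau$ for the probability that it is isomorphic to the tree $\tau$. Its size has law $w$.
\begin{itemize}
\item[(Q3)] Is this tree, rooted uniformly, the local limit of the stationary graph?
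\end{itemize}

\subsection{The main results}

All three questions have a positive answer, and the precise way in which fires start plays no role.

A \emph{fire process} is a graph process on $n$ vertices, with an arbitrary initial state, in which edges arrive as above and clusters burn at arbitrary times, finitely many in each bounded interval. We require only that the process be adapted to a filtration in which the edge clocks are Poisson. A fire may immediately follow a ring. A ring is \emph{surplus} if its two vertices already lie in the same cluster. For $\eta\ge1/n$, we call the process \emph{$\eta$-sparse} if
\begin{equation}\label{sparse}
\E\big[\text{number of fires and surplus rings during }(t,t+1]\big]\le\eta n\quad\text{for all }t\ge0 .
\end{equation}
Throughout, $\|\cdot\|$ is the $\ell^1$ norm.

\begin{thm}\label{Tmain}
There are absolute constants $C,c>0$ such that every $\eta$-sparse fire process satisfies
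\[
\E\|v^n(t)-w\|\le C\big(e^{-ct}+\eta^c\big)\quad\text{for all }t\ge0 .
\]
The R\'ath--T\'oth model is $\eta$-sparse with $\eta=\lambda+1/(n\lambda)$, from any initial state.
\end{thm}

\begin{thm}\label{Tstat}
Under the stationary law of the R\'ath--T\'oth model,
\begin{equation}\label{statbound}
\E\|v^n-w\|\le C\Big(\lambda+\frac1{n\lambda}\Big)^c .
\end{equation}
Moreover, $\|v^n-w\|\to0$ in probability if and only if $\lambda\to0$ and $n\lambda\to\infty$.
\end{thm}

For instance, let $\lambda=n^{-\alpha}$ with $0<\alpha<1$. By (\ref{defw}) and (\ref{statbound}), there is $c_\alpha>0$ such that $\E|v^n_k/w_k-1|\to0$ uniformly in $k\le n^{c_\alpha}$. The steady state thus obeys the $k^{-3/2}$ law over a polynomial range of sizes.

\begin{thm}\label{Teq}
Every solution of (\ref{RT}) on $[0,\infty)$ satisfies, for all $s,t\ge0$,
\[
\|v(t)-w\|\le Ce^{-ct},\qquad |\Phi(t+s)-\Phi(t)-s/2|\le Ce^{-ct},
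\]
with absolute constants $C,c>0$. In particular, $w$ is the only eternal solution, that is, the only solution defined on $(-\infty,\infty)$.
\end{thm}

No moment assumption is made on $v(0)$. For a finite tree $\tau$, let $v^n_\tau(t)$ be the fraction of vertices whose cluster is isomorphic to $\tau$.

\begin{thm}\label{Ttree}
Consider $\eta_n$-sparse fire processes with $\eta_n\to0$, and let $t_n\to\infty$. Then $\sum_\tau|v^n_\tau(t_n)-w_\tau|\to0$ in probability. In particular, this holds under the stationary law of the R\'ath--T\'oth model whenever $1/n\ll\lambda\ll1$.
\end{thm}

The central estimate is short enough to state here. Put
\begin{equation}\label{defy}
y(a)=2\log\cosh(a/2),\qquad \beta(a)=y'(a)=\tanh(a/2),\qquad z(a)=e^{-y(a)}=1-\beta(a)^2 .
\end{equation}
Then $y''=\frac12e^{-y}$, and $\beta z=-z'$ is a probability density on $(0,\infty)$.

\medskip\noindent
{\bf Claim (Lemma \ref{Ldiss}, without error terms).}
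\emph{If $x''=\varphi\,e^{-x}$ on $[0,t]$, with $x(0)=0$ and $x'(t)\le1$, then}
\[
\int_0^t\beta z\,\varphi\,da\le\frac12-\int_0^t\beta\,e^{x-y}\,(x'-\beta)^2\,da .
\]

The characteristics of (\ref{RT}) solve this differential equation, with $\varphi(a)$ the burning rate $a$ units of time in the past. So a moving average of the burning rate never exceeds $1/2$, and it falls short by an amount that measures the distance from equilibrium. On the other hand, edges arrive at rate $1/2$ per vertex, and almost all of them must eventually burn. The long-run burning rate is therefore exactly $1/2$, which forces the shortfall to vanish.

\subsection{Further comments on the literature and related work}

The reduction of (\ref{RT}) to a forced Burgers equation, and the study of its characteristics, are due to R\'ath and T\'oth \cite{RT}. Crane, Freeman and T\'oth \cite{CFT} used characteristics to describe the cluster of a tagged vertex. Crane, R\'ath and Yeo \cite{CRY} described the graph through the ages of its vertices. The hyperbolic functions in (\ref{defy}) appear in the analysis of the steady state in \cite{C}. Identity (\ref{action}) below is a version of the classical Lax--Oleinik formula. To our knowledge, the Claim and its use as a dissipation inequality are new, and convergence to $w$ had not been proved from any initial state other than $w$.

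Convergence to equilibrium is not a general feature of systems in which clusters grow and then shatter. Persistent oscillations were found numerically by Matveev et al.\ \cite{MKSTB}, and were studied by Pego and Vel\'azquez \cite{PV} for Becker--D\"oring dynamics.

If burnt vertices are removed instead of being returned, one obtains mean-field frozen percolation, studied by R\'ath \cite{R}. Removal at a size threshold is treated in \cite{FL,MN}. These systems run out of mass, so they have no non-trivial steady state. At the scale of the critical window, the relevant process is the multiplicative coalescent with linear deletion. Martin and R\'ath \cite{MR} gave a representation of it parallel to that of \cite{L}; see R\'ath, Sz\H{o}ke and Yeo \cite{RSY} for recent progress on frozen percolation at this scale.

\medskip
The paper is organized as follows. Section \ref{Sapprox} reduces the problem to a deterministic statement, Proposition \ref{Pmain}. Section \ref{Schar} introduces backward characteristics, and Section \ref{Smeet} compares them with the steady one. Proposition \ref{Pmain} is proved in Section \ref{Srelax}, and the theorems are deduced in Section \ref{Sconcl}. The letters $C,c$ and the constants implicit in $O(\cdot)$ are absolute, and may change from line to line.

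\section{Approximate solutions}\label{Sapprox}

We treat the random process and the equations together. Fix $T>0$. Let $(v(t))_{0\le t\le2T}$ be probability vectors on $\{1,2,\dots\}$ with c\`adl\`ag coordinates. Let $\Phi$ be non-decreasing and right-continuous, with $\Phi(0)=0$. Put
\[
\nu_k=v_k/k,\qquad m=\sum_k\nu_k\in[0,1].
\]
In a graph, $m$ is the number of clusters per vertex. Define error terms $R_k$, $k\ge0$, by
\begin{align}
\nu_k(t)&=\nu_k(0)+\int_0^t\Big(\frac12\sum_{i+j=k}v_iv_j-v_k\Big)ds+1_{\{k=1\}}\Phi(t)+R_k(t),\quad k\ge1,\label{eqk}\\
m(t)&=m(0)-t/2+\Phi(t)+R_0(t).\label{eqm}
\end{align}
The \emph{defect} of $(v,\Phi)$ on $[0,2T]$ is
\[
\rho=\sup_{t\le2T}|R_0(t)|+\sum_{k\ge1}k^{-3}\sup_{t\le2T}|R_k(t)| .
\]

\begin{Lemma}\label{Lexact}
A solution of (\ref{RT}), with $\Phi$ given by (\ref{defPhi}), has non-decreasing $\Phi$ and defect zero.
\end{Lemma}

\begin{proof}
By definition $R_k=0$ for $k\ge1$. Multiplying (\ref{eqk}) by $k$ and summing gives, for $s<t$,
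\[
\sum_{k\le K}\big(v_k(t)-v_k(s)\big)=\Phi(t)-\Phi(s)-\int_s^t\sum_{i\le K}iv_i\Big(1-\sum_{j\le K-i}v_j\Big)dr .
\]
The integrand is non-negative, and the left side tends to $0$ as $K\to\infty$. Hence $\Phi(t)\ge\Phi(s)$. Next multiply (\ref{eqk}) by $e^{-kx}$ and sum over $k$. The integrand becomes $\psi^2/2-\psi$, where $\psi=\sum_kv_ke^{-kx}$. Letting $x\downarrow0$ gives $R_0=0$.
\end{proof}

\begin{Lemma}\label{Lrandom}
Consider an $\eta$-sparse fire process with $\eta\le1$, and let $t_0\ge0$. Put $v(t)=v^n(t_0+t)$, and let $n\Phi(t)$ be the total size of the clusters burnt during $(t_0,t_0+t]$. Then the defect on $[0,2T]$ satisfies $\E\rho\le C(T+1)\sqrt\eta$.
\end{Lemma}

\begin{proof}
There are $n\nu_k$ clusters of size $k$. Mergers destroy such clusters at rate $(n-k)v_k$, and create them at rate
\[
\frac n2\sum_{i+j=k}v_iv_j-\frac k4\,v_{k/2}\,1_{\{k\text{ even}\}} .
\]
So the drift of $\nu_k$ due to rings differs from the integrand in (\ref{eqk}) by at most $k/n$. Each ring changes $\nu_k$ by at most $2/n$, and rings occur at total rate $(n-1)/2$. The associated martingale therefore has second moment at most $2t/n$. A fire in a cluster of size $j$ adds $j/n$ to both $\nu_1$ and $\Phi$, and subtracts $1/n$ from $\nu_j$. It thus changes each $R_k$ by at most $1/n$. Doob's inequality and (\ref{sparse}) give
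\[
\E\sup_{t\le2T}|R_k(t)|\le4\sqrt{T/n}+2Tk/n+(2T+1)\eta\le Ck(T+1)\sqrt\eta .
\]
Counting clusters shows that, with all counts taken over $(t_0,t_0+t]$,
\[
nR_0(t)=nt/2-\#\{\text{rings}\}+\#\{\text{surplus rings}\}-\#\{\text{fires}\}.
\]
The rings form a Poisson process of rate $(n-1)/2$, so $\E\sup_{t\le2T}|R_0(t)|\le C(T+1)\sqrt\eta$ as well. Summing over $k$ completes the proof.
\end{proof}

The next three sections prove the following statement.

\begin{Proposition}\label{Pmain}
There are absolute constants $C,c>0$ such that, if $(v,\Phi)$ has defect $\rho\le e^{-6T}$ on $[0,2T]$, then $\|v(T)-w\|\le Ce^{-cT}$.
\end{Proposition}

Since $\|v(T)-w\|\le2$, we may assume that $T\ge8$. Until the end of Section \ref{Srelax} we fix such a pair $(v,\Phi)$, and write
\[
\eps=e^{-T},\qquad\kappa=T^2e^{-T}.
\]
By (\ref{eqm}), $\Phi(2T)\le T+2$. Also
\begin{equation}\label{errsum}
\sum_{k\ge1}k^2e^{-k\eps}\sup_{t\le2T}|R_k(t)|\le\rho\,\sup_kk^5e^{-k\eps}\le C\rho\,\eps^{-5}\le C\eps .
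\end{equation}

\section{Backward characteristics}\label{Schar}

For $x>0$ define
\[
\Gamma(s,x)=\sum_k\nu_k(s)e^{-kx},\qquad\psi(s,x)=\sum_kv_k(s)e^{-kx},\qquad u(s,x)=1-\psi(s,x).
\]
Note that
\begin{equation}\label{trivial}
0\le\Gamma(s,x)\le\psi(s,x)\le e^{-x},\qquad 0\le m(s)-\Gamma(s,\eps)\le\eps .
\end{equation}

Fix $t\in(0,2T]$, and measure time backwards from $t$ by the \emph{age} $a=t-s$. Let $\mu=\mu_t$ be the measure on $[0,t)$ with
\[
\mu[0,a)=\Phi(t)-\Phi(t-a).
\]
The \emph{backward characteristic} $x=x_t$ is the solution of
\[
x(a)=\eps+\int_0^aU(b)\,db,\qquad U(b):=u(t-b,x(b)),\qquad 0\le a\le t .
\]
On $[\eps,\infty)$, the function $u(s,\cdot)$ takes values in $[0,1]$ and has Lipschitz constant at most $1/\eps$. Picard iteration therefore gives a unique solution, which is jointly measurable in $(t,a)$. We write $x'$ for $U$, so that $x'(a)$ is defined for every $a$.

\begin{Lemma}\label{Lpaths}
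(a) Let $\xi$ be absolutely continuous on $[0,t]$, with $\xi(0)=\eps$ and $0\le\xi'\le1$. Then
\begin{equation}\label{action}
\begin{split}
m(t)={}&\Gamma(0,\xi(t))+\int e^{-\xi}d\mu-\frac12\int_0^t(1-\xi')^2da\\
&+\frac12\int_0^t\big(u(t-a,\xi(a))-\xi'(a)\big)^2da+O(\kappa).
\end{split}
\end{equation}
(b) Put $p(a)=x'(0)+\int_{[0,a)}e^{-x}d\mu$. Then $x'(a)=p(a)+O(T\eps)$ for all $a\in[0,t]$.

\noindent
(c) If $\theta$ is Lipschitz on $[0,t]$, with $\theta(0)=0$ and $|\theta|,|\theta'|\le6$, then
\begin{equation}\label{weak}
\int\theta e^{-x}d\mu=\int_0^t(1-x')\,\theta'\,da-\theta(t)\big(1-x'(t)\big)+O(\kappa).
\end{equation}
\end{Lemma}

\begin{proof}
By (\ref{eqk}), $\tilde\nu_k=\nu_k-R_k$ has bounded variation. The product rule for $s\mapsto\tilde\nu_k(s)e^{-k\xi(t-s)}$ gives
\begin{equation}\label{product}
\begin{split}
\tilde\nu_k(t)e^{-k\eps}-\tilde\nu_k(t-a)e^{-k\xi(a)}={}&\int_0^a\Big(\frac12\sum_{i+j=k}v_iv_j-v_k+k\xi'\tilde\nu_k\Big)e^{-k\xi}\,db\\
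&+1_{\{k=1\}}\int_{[0,a)}e^{-\xi}d\mu .
\end{split}
\end{equation}
In the first integral, $v$ and $\tilde\nu$ are evaluated at $t-b$, and $\xi,\xi'$ at $b$. We shall sum (\ref{product}) over $k$ with weights $1$ or $k$. All the series converge absolutely since $\xi\ge\eps$. By (\ref{errsum}), replacing $\tilde\nu_k$ by $\nu_k$ costs $O(T\eps)$ in total.

Use the weights $1$, with $a=t$. The integrand becomes
\[
\tfrac12\psi^2-(1-\xi')\psi=\tfrac12(u-\xi')^2-\tfrac12(1-\xi')^2 .
\]
Together with (\ref{trivial}), this proves (a).

Use the weights $k$, with $\xi=x$. The integrand becomes $(\psi-1+x')\sum_kkv_ke^{-kx}$, which is zero. The left side becomes $U(a)-U(0)$. This proves (b).

Finally, $dp=e^{-x}d\mu$. Integration by parts gives
\[
\int\theta e^{-x}d\mu=\theta(t)\big(p(t)-1\big)+\int_0^t(1-p)\,\theta'\,da ,
\]
and (c) follows from (b).
\end{proof}

\begin{rem}
The following heuristic picture is not needed in the proofs. In Uribe's diagram \cite{L}, a cluster of size $k$ starts at an exponential height of rate $k$, and descends at a speed proportional to the mass below it. The fraction of the mass below height $x$ is approximately $u(s,x)$. Characteristics are thus the macroscopic lines of that diagram. Without fires they are straight. A fire puts vertices back at fresh exponential heights of rate $1$, and this bends the lines as in Lemma \ref{Lpaths}(b).
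\end{rem}

\section{Characteristics meet the steady state}\label{Smeet}

For the constant solution $w$ we have $u=\sqrt{1-e^{-x}}$, and the function $y$ of (\ref{defy}) solves $y'=\sqrt{1-e^{-y}}$. So $y$ is the steady backward characteristic. We shall use the relations
\[
\beta'=\tfrac12(1-\beta^2),\qquad a-\log4\le y(a)\le a,\qquad e^{-a}\le z(a)\le4e^{-a}.
\]
The deviation of $x_t$ from the steady characteristic is
\[
\delta(a)=\delta_t(a)=x_t(a)-\eps-y(a),\qquad\delta'=x_t'-\beta .
\]
It satisfies $\delta(0)=0$ and $|\delta'|\le1$. Since $x'\le1$, it also satisfies $e^\delta\le4$. Define
\[
D(t)=\int_0^t\beta e^{\delta}(\delta')^2\,da,\qquad
L(t)=\frac12\int_0^t\big(u(t-a,\eps+y(a))-\beta(a)\big)^2da .
\]
Up to small errors, $L$ will be a Lyapunov function with dissipation $D$.

\begin{Lemma}\label{Ldiss}
For $0<t\le2T$,
\[
\int\beta z\,d\mu_t\le\frac12-D(t)+O(\kappa).
\]
\end{Lemma}

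\begin{proof}
Apply (\ref{weak}) with $\theta=\beta e^\delta$. Then $\theta e^{-x}=e^{-\eps}\beta z$, and dropping the factor $e^{-\eps}$ costs at most $\eps\Phi(2T)=O(\kappa)$. The boundary term $-\theta(t)(1-x'(t))$ is non-positive. Since $\beta(1-\beta)-\beta'=-\frac12(1-\beta)^2$,
\begin{align*}
(1-x')\theta'&=(1-\beta-\delta')(\beta'+\beta\delta')e^\delta\\
&=\Big((1-\beta)\beta'-\tfrac12(1-\beta)^2\delta'\Big)e^\delta-\beta e^\delta(\delta')^2\\
&=-\Big(\tfrac12(1-\beta)^2e^\delta\Big)'-\beta e^\delta(\delta')^2 .
\end{align*}
The integral of the last line over $[0,t]$ is at most $\frac12-D(t)$.
\end{proof}

Put $\ell=\frac12\int_0^\infty(1-\beta)^2da$, which is finite, and
\[
H(t)=m(0)+\ell-\frac t2+\int(1-z)\,d\mu_t .
\]
Since $1-z(a)=\int_0^a\beta z\,db$, Fubini's theorem shows that $H$ is absolutely continuous, with $H'(t)=\int\beta z\,d\mu_t-\frac12$. By Lemma \ref{Ldiss},
\begin{equation}\label{Hprime}
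H'(t)\le-D(t)+O(\kappa).
\end{equation}

\begin{Lemma}\label{LL}
For $0<t\le2T$,
\begin{align}
L(t)&=H(t)+O(\kappa+e^{-t}),\label{LH}\\
L(t)&\le\int_0^te^\delta(\delta')^2\,da+O(\kappa+e^{-t}).\label{Lupper}
\end{align}
\end{Lemma}

\begin{proof}
Formula (\ref{action}) with $\xi=\eps+y$ reads
\begin{equation}\label{act1}
m(t)=\Gamma(0,\eps+y(t))+\int e^{-\eps}z\,d\mu-\frac12\int_0^t(1-\beta)^2da+L(t)+O(\kappa).
\end{equation}
The first term on the right lies in $[0,z(t)]$, and $\frac12\int_0^t(1-\beta)^2da=\ell+O(e^{-t})$. Substituting (\ref{eqm}) for $m(t)$ gives (\ref{LH}).

Formula (\ref{action}) with $\xi=x$ reads
\[
m(t)=\Gamma(0,x(t))+\int e^{-x}d\mu-\frac12\int_0^t(1-x')^2da+O(\kappa).
\]
Compare this with (\ref{act1}), and use $e^{-\eps}z=e^{\delta-x}$. We obtain
\[
L(t)\le\Gamma(0,x(t))+\int(1-e^\delta)e^{-x}d\mu+\int_0^t\Big((1-\beta)\delta'-\tfrac12(\delta')^2\Big)da+O(\kappa).
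\]
By (\ref{weak}) with $\theta=1-e^\delta$, the integral against $\mu$ equals
\[
-\int_0^t(1-\beta-\delta')\,\delta'e^\delta\,da+\big(e^{\delta(t)}-1\big)\big(1-x'(t)\big)+O(\kappa).
\]
By (\ref{trivial}), $\Gamma(0,x(t))\le1-x'(t)\le e^{-x(t)}$. So the two boundary terms add up to at most $e^{\delta(t)-x(t)}\le z(t)$. Therefore
\[
L(t)\le\int_0^te^\delta(\delta')^2da-\int_0^t(1-\beta)\,(e^\delta-1-\delta)'\,da+z(t)+O(\kappa).
\]
The function $e^\delta-1-\delta$ is non-negative and vanishes at $0$, while $1-\beta$ is positive and decreasing. Integration by parts shows that the second integral is non-negative, and (\ref{Lupper}) follows.
\end{proof}

The integral in (\ref{Lupper}) differs from $D(t)$ by the weight $\beta$, which vanishes at age $0$. To control small ages, we observe that the fires which are recent at time $t$ are seen again, at a larger age, by the characteristic started at time $t+h$. For $h\in(0,1/3]$ put
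\[
N(t)=\int_0^{t\wedge3h}(\delta_t')^2\,da\le1 .
\]

\begin{Lemma}\label{LN}
There is an absolute constant $h\in(0,1/3]$ such that, for $3h\le t\le2T-h$,
\[
N(t)\le\tfrac14N(t+h)+C\big(D(t)+D(t+h)+\kappa\big).
\]
\end{Lemma}

\begin{proof}
The constants below do not depend on $h$ until $h$ is chosen. Put $I(t)=\int_0^{3h}|\delta_t'|\,da$. On $[0,3h]$ we have $|\delta_t|\le I(t)\le1$ and $0\le x_t\le2$.

Let $a\le3h$. Since $d\mu=e^xdp$, integration by parts and Lemma \ref{Lpaths}(b) give
\[
\Phi(t)-\Phi(t-a)=e^{x(a)}x'(a)-e^\eps x'(0)-\int_0^ae^x(x')^2db+O(\kappa).
\]
The steady counterpart, which follows from $e^y\beta'=\frac12$, is
\[
\frac a2=e^{y(a)}\beta(a)-\int_0^ae^y\beta^2db .
\]
On $[0,3h]$ we have
\[
e^xx'-e^y\beta=e^x\delta'+O(I(t)+\eps),\qquad e^x(x')^2-e^y\beta^2=O(|\delta'|+I(t)+\eps).
\]
Write $\bar\Phi(s)=\Phi(s)-s/2$. Subtract the two identities, and then take the difference of the results at two ages $a,b\in[0,3h]$. This gives
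\begin{equation}\label{twoages}
\bar\Phi(t-b)-\bar\Phi(t-a)=e^{x_t(a)}\delta_t'(a)-e^{x_t(b)}\delta_t'(b)+O(I(t)+\kappa).
\end{equation}

The left side of (\ref{twoages}) is unchanged when $(t,a,b)$ is replaced by $(t+h,a+h,b+h)$. Hence, for $a\in[0,h]$ and $b\in[h,2h]$,
\[
|\delta_t'(a)|\le C\Big(|\delta_t'(b)|+|\delta_{t+h}'(a+h)|+|\delta_{t+h}'(b+h)|+I(t)+I(t+h)+\kappa\Big).
\]
Square this, integrate over $a\in[0,h]$, and average over $b\in[h,2h]$. Using $I^2\le3hN$, and adding $\int_h^{3h}(\delta_t')^2da$ to both sides, we get
\[
N(t)\le C\int_h^{3h}\big((\delta_t')^2+(\delta_{t+h}')^2\big)da+C_0h^2\big(N(t)+N(t+h)\big)+C\kappa ,
\]
with $C_0$ absolute. Choose $h$ so that $C_0h^2\le1/5$. On $[h,3h]$ we have $\beta e^\delta\ge\beta(h)/e$, so the integral is at most $e\,(D(t)+D(t+h))/\beta(h)$. Rearranging proves the lemma.
\end{proof}

From now on $h$ has this value. Splitting the integral in (\ref{Lupper}) at age $3h$ gives
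\begin{equation}\label{LND}
L(t)\le C\big(N(t)+D(t)+\kappa+e^{-t}\big).
\end{equation}

\section{Exponential relaxation}\label{Srelax}

We now combine these estimates, and then pass from $L$ to the cluster size distribution.

\begin{Lemma}\label{Ldecay}
There is an absolute constant $\gamma\in(0,1/2]$ such that
\[
\int_{T/2}^{3T/2}L(t)\,dt\le Ce^{-\gamma T/2}.
\]
\end{Lemma}

\begin{proof}
For $\gamma\in(0,1/2]$ put
\[
W(t)=e^{\gamma(T-|t-T|)},\qquad\langle F\rangle=\int_0^{2T}W(t)F(t)\,dt .
\]
Then $W(0)=W(2T)=1$, $|W'|\le\gamma W$ and $W(t)\le2W(t+h)$. Moreover $\langle\kappa+e^{-t}\rangle\le C$, uniformly in $\gamma$. The functions $L,D,N$ are bounded on $[0,2T]$, so all the integrals below are finite.

Integrate Lemma \ref{LN} against $W$. On the omitted intervals $[0,3h]$ and $[2T-h,2T]$ we have $N\le1$ and $W\le2$. Thus $\langle N\rangle\le\frac12\langle N\rangle+C(1+\langle D\rangle)$. With (\ref{LND}), this gives
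\[
\langle L\rangle\le C_1\big(1+\langle D\rangle\big),
\]
where $C_1\ge1$ does not depend on $\gamma$.

In the other direction, (\ref{Hprime}) and integration by parts give
\[
\langle D\rangle\le H(0)-H(2T)+\gamma\langle|H|\rangle+C .
\]
Here $H(0)\le1+\ell$. By (\ref{LH}) and $L\ge0$, we have $H(2T)\ge-C$ and $\langle|H|\rangle\le\langle L\rangle+C$. So $\langle D\rangle\le\gamma\langle L\rangle+C$.

Taking $\gamma=1/(2C_1)$ yields $\langle L\rangle\le C$. Finally, $W\ge e^{\gamma T/2}$ on $[T/2,3T/2]$.
\end{proof}

\begin{Lemma}\label{Lv1}
Put $s_0=T/2+1$. Then $\sigma:=\sup_{s_0\le s\le T}|v_1(s)-\frac12|\le Ce^{-\gamma T/13}$.
\end{Lemma}

\begin{proof}
By (\ref{defw}), $1-\beta=\sum_kw_kz^k$. Both $\psi(s,\eps+y)-v_1(s)e^{-\eps}z$ and $1-\beta-z/2$ lie in $[0,z^2]$. Hence, for every $a\ge0$,
\[
|v_1(s)-\tfrac12|\le\frac{|u(s,\eps+y(a))-\beta(a)|}{z(a)}+z(a)+\eps .
\]
Let $B=\gamma T/8$. Square this inequality, and integrate over $a\in[B,B+1]$ and $s\in[T/2,T+1]$. In this range $t=s+a$ lies in $[T/2,3T/2]$. Lemma \ref{Ldecay} gives
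\begin{equation}\label{v1L2}
\int_{T/2}^{T+1}\big(v_1(s)-\tfrac12\big)^2ds\le Ce^{2B-\gamma T/2}+CTe^{-2B}\le CTe^{-\gamma T/4}.
\end{equation}

By (\ref{eqk}), the function $v_1(s)-R_1(s)+s$ is non-decreasing. Let $s\in[s_0,T]$, and suppose that $d=|v_1(s)-\frac12|\ge8\rho$. Then $|v_1-\frac12|\ge d/2$ throughout one of the intervals $[s,s+d/4]$ and $[s-d/4,s]$. By (\ref{v1L2}), $d^3\le CTe^{-\gamma T/4}$. Since $\rho\le e^{-6T}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pmain}]
Put $e_k=v_k-w_k$ and $\bar v=(v+w)/2$. For $k\ge2$ put $d_k=\nu_k-R_k-w_k/k$, so that $e_k=kd_k+kR_k$. Since $w_k=\frac12\sum_{i+j=k}w_iw_j$, equation (\ref{eqk}) shows that $d_k$ is absolutely continuous, with
\[
d_k'=\sum_{i+j=k}\bar v_ie_j-e_k .
\]
Consequently, almost everywhere,
\begin{equation}\label{absd}
|d_k|'\le\sum_{i+j=k}\bar v_i|e_j|-k|d_k|+k|R_k| .
\end{equation}

For $s\in[s_0,T]$, let $\zeta(s)=y((T-s)/2)$ and $b(s)=\beta((T-s)/2)$. Then $\zeta(T)=0$ and $\zeta'=-b/2$. By (\ref{defw}),
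\[
\sum_i\bar v_ie^{-i\zeta}\le\tfrac12+\tfrac12(1-b)=1-b/2 .
\]
Fix an integer $K\ge2$, and let $S(s)=\sum_{k=2}^K|d_k(s)|e^{-k\zeta(s)}$. We use (\ref{absd}), together with $|e_1|\le\sigma$ and $\sum_{k\le K}k|R_k|\le K^4\rho$, to obtain
\[
S'\le\Big(\sum_i\bar v_ie^{-i\zeta}-1+\frac b2\Big)\sum_{k=2}^Kk|d_k|e^{-k\zeta}+\sigma+2K^4\rho\le\sigma+2K^4\rho .
\]
Also $S(s_0)\le2e^{-2\zeta(s_0)}+K^3\rho\le Ce^{-T/2}+K^3\rho$. Therefore
\[
\sum_{k\le K}|e_k(T)|\le\sigma+KS(T)+K^4\rho\le CKT\big(\sigma+K^4\rho+e^{-T/2}\big).
\]

Both $v(T)$ and $w$ are probability vectors, and $\sum_{k>K}w_k\le CK^{-1/2}$. Hence
\[
\|v(T)-w\|=2\sum_k\big(w_k-v_k(T)\big)^+\le2\sum_{k\le K}|e_k(T)|+CK^{-1/2}.
\]
Take $K=\lceil e^{\gamma T/26}\rceil$ and apply Lemma \ref{Lv1}. This gives $\|v(T)-w\|\le Ce^{-\gamma T/52}$.
\end{proof}

\section{Conclusions}\label{Sconcl}

\begin{proof}[Proof of Theorem \ref{Teq}]
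By Lemma \ref{Lexact}, Proposition \ref{Pmain} applies with $T=t$, which gives the first bound. The second follows from the first, because $\Phi(t+s)-\Phi(t)-s/2=m(t+s)-m(t)$. For an eternal solution, apply the first bound from a starting time that tends to $-\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmain}]
We may assume that $\eta<1$ and $t>0$. Put $T=\min\{t,\frac1{24}\log(1/\eta)\}$, and consider the process on $[t-T,t+T]$. By Lemma \ref{Lrandom} and Markov's inequality,
\[
\mathbb P(\rho>e^{-6T})\le C(T+1)e^{6T}\sqrt\eta\le C\eta^{1/5}.
\]
Off this event Proposition \ref{Pmain} applies. So $\E\|v^n(t)-w\|\le Ce^{-cT}+C\eta^{1/5}$, which is a bound of the required form.

Now consider the R\'ath--T\'oth model, and let $\chi=\sum_kkv^n_k$. Fires occur at rate $\lambda n$, and surplus rings at rate $(\chi-1)/2$. The number of clusters has drift
\begin{equation}\label{drift}
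\lambda n(\chi-1)-(n-\chi)/2 .
\end{equation}
This number always lies between $1$ and $n$. Hence $\lambda n\int_t^{t+1}\E(\chi-1)\,ds\le3n/2$. The left side of (\ref{sparse}) is therefore at most $\lambda n+1/\lambda$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tstat}]
Start the model from its stationary law and let $t\to\infty$ in Theorem \ref{Tmain}. This gives (\ref{statbound}), and hence the ``if'' statement.

For the converse, note that under the stationary law the drift (\ref{drift}) has mean zero. So does the drift $\lambda(\chi-v^n_1)-(1-1/n)v^n_1$ of $v^n_1$. Thus
\[
\E\chi=\frac{1+2\lambda}{2\lambda+1/n},\qquad\E v^n_1=\frac{\lambda\,\E\chi}{1+\lambda-1/n}.
\]
Suppose that $\|v^n-w\|\to0$ in probability. Since $\chi/n\le K/n+\sum_{k>K}v^n_k$ for every $K$, we have $\E\chi/n\to0$. The first formula then forces $n\lambda\to\infty$. The second now gives $\E v^n_1=1-\frac1{2(1+\lambda)}+o(1)$, and this tends to $w_1=\frac12$ only if $\lambda\to0$.
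\end{proof}

\begin{proof}[Proof of Theorem \ref{Ttree}]
For trees $\tau_1,\tau_2,\tau$, let $q(\tau_1,\tau_2;\tau)$ be the probability that joining a uniform vertex of $\tau_1$ to a uniform vertex of $\tau_2$ produces $\tau$. Put
\[
Q_\tau(v)=\frac12\sum_{\tau_1,\tau_2}q(\tau_1,\tau_2;\tau)\,v_{\tau_1}v_{\tau_2}.
\]
This is a finite sum over trees smaller than $\tau$. By the definition of the steady state cluster, $w_\tau=Q_\tau(w)$ whenever $|\tau|\ge2$.

We show by induction on $k=|\tau|$ that $\E|v^n_\tau(t_n)-w_\tau|\to0$ for every sequence $t_n\to\infty$. The case $k=1$ follows from Theorem \ref{Tmain}. Let $k\ge2$ and fix $A>0$. A cluster isomorphic to $\tau$ can be created only by the merger of two trees. It can be lost through a merger, a surplus ring or a fire. The computation in Lemma \ref{Lrandom} therefore gives, for $t_n-A\le t\le t_n$,
\[
v^n_\tau(t)=v^n_\tau(t_n-A)+k\int_{t_n-A}^t\big(Q_\tau(v^n(s))-v^n_\tau(s)\big)ds+R^n_\tau(t),
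\]
where $\E\sup_t|R^n_\tau(t)|\le Ck^2(A+1)\sqrt{\eta_n}$. Solving this linear equation,
\[
v^n_\tau(t_n)=\int_0^Ake^{-ka}Q_\tau\big(v^n(t_n-a)\big)da+O\Big(e^{-A}+\sup_t|R^n_\tau(t)|\Big).
\]
The induction hypothesis and dominated convergence give $\limsup_n\E|v^n_\tau(t_n)-w_\tau|\le Ce^{-A}$. Letting $A\to\infty$ completes the induction.

Since $\sum_\tau w_\tau=1$ and $\sum_\tau v^n_\tau\le1$, convergence of each coordinate implies convergence in $\ell^1$.
\end{proof}

\begin{rem}
Condition (\ref{sparse}) is easy to check for other mechanisms. Suppose that a cluster burns as soon as it has at least $\omega\ge2$ vertices, and that all initial clusters are smaller than this. Surplus rings then occur at rate at most $\omega/2$. Each fire raises the number of clusters by at least $\omega/2$, so the expected number of fires in a unit interval is at most $3n/\omega$. The process is $(3/\omega+\omega/n)$-sparse, and Theorems \ref{Tmain} and \ref{Ttree} give the same steady state whenever $1\ll\omega\ll n$.
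\end{rem}

\begin{rem}
Some questions are left open. The exponent $c$ in (\ref{statbound}) is far from optimal, so our argument does not locate the cutoff of the power law or the size of the largest stationary cluster. The burning rate in Theorem \ref{Teq} is controlled only in integrated form. Finally, the Claim uses the exact form $e^{-x}$ of the forcing term. It would be interesting to know whether oscillations can occur when a burnt cluster breaks into pieces of several different sizes.
\end{rem}

\end{document}
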